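\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\lpt}{\operatorname{lpt}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Longest Paths and Longest Cycles in Planar Graphs\\ Have Bounded Transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{125mm}
{\bf Abstract.} In 1972 Zamfirescu asked whether for every $j$ there are graphs, and planar graphs, of given connectivity in which any $j$ vertices are missed by some longest path or by some longest cycle. Such graphs were recently shown to exist for every $j$. We prove that in the plane the answer is the opposite one: there is an absolute constant $K$ such that $K$ vertices suffice to meet all longest paths of any connected planar graph, and all longest cycles of any 2-connected planar graph. The proof combines circle packings with rerouting arguments. We close with open problems.
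\end{minipage}
\end{center}

\section{Introduction}

For a graph $G$, let $\lpt(G)$ be the least number of vertices needed to meet all longest paths of $G$, and define $\lct(G)$ in the same way for longest cycles. Thus $\lpt(G)>j$ says that any $j$ vertices are missed by some longest path. Any two longest paths of a connected graph intersect, and so do any two longest cycles of a 2-connected graph. This article is about how large the two parameters can be when the graph is planar.

Gallai~\cite{Ga68} asked whether $\lpt(G)=1$ for every connected graph. Walther~\cite{Wa69} found a planar counterexample and asked whether $\lpt$ is bounded. T.~Zamfirescu~\cite{Za72,Za76} posed the problem for paths and for cycles, for each connectivity, and both for arbitrary and for planar graphs; see the survey~\cite{SZZ13}. Graphs in which any two vertices can be missed were given by Gr\"unbaum~\cite{Gr74}, and planar ones by Zamfirescu~\cite{Za76}. Planarity has seldom been an obstacle in this area. Gr\"unbaum conjectured that no planar graph is hypohamiltonian, which Thomassen~\cite{Th76} disproved. Goedgebeur, Renders, Wiener, and C.~T.~Zamfirescu~\cite{GRWZ24} even found non-hamiltonian planar graphs which become hamiltonian on deleting any vertex or any two adjacent vertices.

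For arbitrary graphs the main questions have lately been settled. Jooken~\cite{Jo26} constructed hypohamiltonian graphs of arbitrarily high connectivity. Lin and Wang~\cite{LW26} constructed, for every $j$, graphs of order $n$ and circumference $n-j$ in which any $j$ vertices are missed by a longest cycle, refuting the conjecture of Gr\"unbaum which motivates~\cite{GRWZ24}. Wang and Zhao~\cite{WZ26} showed that $\lpt$ and $\lct$ can be $\Omega(\log n)$. In the other direction, Rautenbach and Sereni~\cite{RS14} proved that $\lpt$ exceeds the tree-width by at most one, which gives $O(\sqrt n)$ for planar graphs. Norin, Steiner, Thomass\'e, and Wollan~\cite{NSTW} obtained this order for all graphs. We shall prove that $\lpt$ and $\lct$ are bounded by an absolute constant on connected and on 2-connected planar graphs, respectively. So for all large $j$, the planar graphs sought by Zamfirescu do not exist.

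In Section~\ref{sect:havens} we state the result and collect tools which do not need planarity. One of them is a variant of the theorem of Bondy and Locke~\cite{BL81} on paths and cycles in 3-connected graphs.

In Section~\ref{sect:cells} we draw the graph by means of a circle packing and define \emph{cells}, in which paths can be rerouted locally. The use of area in a circle packing follows~\cite{MTTV97,BS01}, and Lemma~\ref{lem:cross} is modelled on the patching lemma for Euclidean tours, see~\cite{Ar98}.

In Section~\ref{sect:proof} we consider an extremal family of disjoint cells, each of which meets all longest paths or cycles. We show that in most of these cells, the bulk of any path can be cut off by few vertices. A longest path or cycle avoiding suitable cuts then gains little from its visit to some cell, and can be made longer there. Section~\ref{sect:last} contains open problems.

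We finish this section with notation. For a subgraph $H$ and a vertex set or subgraph $U$, we use $H\cap U$ also for the set of their common vertices. An \emph{$A$--$B$ path} meets $A$ only in its first and $B$ only in its last vertex. A \emph{linear forest} is a disjoint union of paths of positive length. We write $N(U)$ for the set of neighbours of $U$ outside $U$, and $N[U]:=U\cup N(U)$. A \emph{virtual edge} is an auxiliary edge which is not part of the graph or its drawing. By $x\ll y$ we mean that $y$ is sufficiently large in terms of $x$ and all earlier constants. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless indicated.

\section{A problem of Zamfirescu}
\label{sect:havens}

\begin{theorem}\label{thm:main}
There is a constant $K$ with the following property. Let $G$ be a connected planar graph, and let $\mathcal C$ be a family of longest paths of $G$ or a family of pairwise intersecting longest cycles of $G$. Then some set of at most $K$ vertices meets every member of $\mathcal C$.
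\end{theorem}

\begin{corollary}\label{cor:apex}
If a connected graph $G$ can be made planar by deleting $h$ vertices, then $\lpt(G)\le K+h$. If $G$ is also $2$-connected, then $\lct(G)\le K+h$.
\end{corollary}

\begin{proof}
The longest paths or cycles avoiding the $h$ vertices intersect pairwise, so they lie in one component of what remains. Apply Theorem~\ref{thm:main} to this component.
\end{proof}

Henceforth $G$ and $\mathcal C$ are as in Theorem~\ref{thm:main}. The members of $\mathcal C$ are \emph{tours}, and a vertex set or subgraph is a \emph{transversal} if it meets every tour. We assume that no transversal has at most $K$ vertices, and shall reach a contradiction for large $K$.

A \emph{haven} of order $k$ in a graph $H$ (cf.~\cite{ST93}) assigns to every set $X$ of fewer than $k$ vertices a component $\eta(X)$ of $H-X$, so that $X\subseteq X'$ implies $\eta(X')\subseteq\eta(X)$. It extends to any supergraph of $H$, by taking the component containing $\eta(X\cap H)$. It also induces the haven $X'\mapsto\eta(X\cup X')$ in $\eta(X)$. \emph{The order of a haven is always assumed to be sufficiently large in terms of the integer parameters of the statement at hand.}

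A \emph{$k$-island} is a component of $H-X$ other than $\eta(X)$, where $|X|\le k$. The \emph{rank} of $U$ is the least size of a set $X$ with $U\cap\eta(X)=\emptyset$, and is infinite if there is none. Such a smallest set is a \emph{tight cut} for $U$. A set is \emph{independent} if its rank equals its size; this has nothing to do with adjacency. Put
\[\|U\|_k:=\min_{|X|\le k}|U\cap\eta(X)|.\]
Rank is subadditive, and $\|U\cup U'\|_{k+k'}\le\|U\|_k+\|U'\|_{k'}$. We use the following properties.

\smallskip
\noindent (H1) In the range of sizes we use, the independent sets form a matroid with the above rank function. In particular, the span of a set has the same rank as the set. Indeed, a haven of order $3k$ defines a tangle of order $k$, and this is its matroid~\cite[Section 12]{RS91}.\\[1mm]
(H2) Two sets of rank at least $k$ are joined by $k$ disjoint paths, by Menger's theorem.\\[1mm]
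(H3) Suppose that each of some disjoint connected subgraphs contains a vertex of a given independent set. Then all but $2|X|$ of them lie in $\eta(X)$. So a set of rank $k$ meets at most $2k$ of them.\\[1mm]
(H4) A tight cut $Y$ is independent, since $Y\cap\eta(X)=\emptyset$ implies $\eta(X)\subseteq\eta(Y)$.
\smallskip

For $|X|\le K$, the tours avoiding $X$ lie in one component $\beta(X)$ of $G-X$. This defines a haven $\beta$. Every set of finite $\beta$-rank is avoided by a tour, and transversals have infinite $\beta$-rank. A set of $\beta$-rank $k$ meets at most $k$ members of a family of disjoint connected transversals.

In the next four lemmas, $\eta$ is a haven in an arbitrary graph $H$. Let $\cl_k(U)$ be the union of $U$ and all sets $N[D]$, where $D$ is a $k$-island meeting $U$.

\begin{lemma}\label{lem:closure}
If $U$ has rank at most $k$, then $\cl_k(U)$ has rank at most $k+k^24^k$.
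\end{lemma}

\begin{proof}
Let $X$ be a tight cut for $U$. If an island $D$ meets $U$ but not $X$, then $N[D]$ misses $\eta(X)$. So it suffices to show that the union of the sets $N[D]$, over the $k$-islands containing a given vertex $v$, has rank at most $k4^k$. Otherwise, by (H1), some $k4^k+1$ or fewer of these sets already have a union of larger rank. Let $X'$ be the union of the corresponding sets $N(D)$ and put $T:=\eta(X')$.

Each of these islands is a connected set $R\ni v$ with $|N(R)|\le k$ and $N[R]\cap T=\emptyset$. By the bound on important separators~\cite{Ma06}, \cite[Chapter 8]{Cy15}, at most $4^k$ such sets $R$ are maximal under inclusion. For each of them $\eta(N(R))$ meets $T$, so $N[R]$ has rank at most $k$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:join}
Let $Y$ be independent with $|Y|\le k$. Let $F$ be a possibly empty linear forest in a supergraph of $H$, disjoint from $\eta(Y)$ and with all end-vertices in $Y$. Then $F\cup H$ has a cycle of rank at least $k$ which contains $F$.
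\end{lemma}

\begin{proof}
By a theorem of Marx, Seymour, and Wollan~\cite{MSW17}, $H$ has a $4k\times4k$ grid minor in which every row has rank at least $4k$ and each of the top $|Y|$ branch sets of the first column contains a vertex of $Y$. The other branch sets lie in $\eta(Y)$. A cycle meeting $k$ rows has rank at least $k$. If $F$ is empty, take the perimeter of the grid.

Otherwise order the end-vertices of $F$ by their rows. While there are at least two components, some two consecutive unpaired end-vertices lie in different components; pair them and regard the components as joined. Finally pair the last two. No two pairs cross. Join the pair in rows $i<j$ along these rows and column $j-i+1$. For the pair with smallest $i$, instead follow row $i$ to the last column, go down to the last row, and return by the previous column and row $j$. These paths are disjoint, have their inner vertices in $\eta(Y)$, and complete the cycle.
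\end{proof}

\begin{lemma}\label{lem:close}
Let $P$ be a path in $H$.

{\rm (i)} If $P$ has disjoint initial and final segments $P',P''$ of rank at least $3$, then its other vertices are covered by six cycles of rank at least $2$.

{\rm (ii)} If $W\subseteq V(P)$, $\|W\|_{7k+6}\ge w>0$, and $|X|\le k$, then some cycle of rank at least $2$ in $\eta(X)$ contains at least $w/(6k+6)$ vertices of $W$.
\end{lemma}

\begin{proof}
(i) Contract $P'$ and $P''$ to vertices $s'$ and $s''$, keeping parallel edges. By (H2) there are three internally disjoint $s's''$-paths. Choose them with the fewest edges outside $P$. A \emph{rung} is a subpath of $P$ with both end-vertices, but no edge or inner vertex, on these paths.

No rung has both end-vertices on one path, and no two rungs between the same two paths cross. Otherwise we could reroute along the rung or rungs. The discarded parts form a cycle with them, so they contain an edge outside $P$, contrary to our choice. Thus the rungs between two given paths are linearly ordered. Every vertex is in at most two rungs, so those in odd positions are disjoint, as are those in even positions. Either class lies on an $s's''$-path which zigzags between the two paths, and the third path closes it to a cycle.

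The six cycles so obtained cover the three paths and all rungs. They lift to cycles of $H$ meeting both $P'$ and $P''$. For any vertex $v$, one of $P',P''$ lies in $\eta(\{v\})$, so these cycles have rank at least~$2$.

(ii) Work in $\eta(X)$. It contains at most $k+1$ maximal subpaths of $P$, and one of them, $P_1$, has $\|W\cap P_1\|_6\ge w/(k+1)$. Apply (i) to $P_1$ and its shortest initial and final segments of rank~$3$.
\end{proof}

\begin{lemma}\label{lem:merge}
{\rm (i)} If $W$ lies on a cycle of rank at least $2$, then for every $k$ some cycle of rank at least $k$ contains at least half of $W$.

{\rm (ii)} For every $n$ there is a $k$ such that if $n$ disjoint cycles of rank at least $k$ have total length $g$, then some cycle of rank at least $2$ has length at least $g/2$.
\end{lemma}

\begin{proof}
(i) If the given cycle $Z$ has rank less than $k$, let $X$ be a tight cut for it. By Lemma~\ref{lem:join}, $\eta(X)$ has a cycle $Z'$ of rank at least $2k$. Join $Z$ to $Z'$ by two disjoint paths. Keep an arc of $Z$ containing half of $W$ and an arc of $Z'$ of rank at least $k$.

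(ii) We merge the cycles one at a time into the first. Let the current cycle $Z$ contain an independent set $I$ with $n\ll|I|\le k$. There are $|I|$ disjoint paths from $Z$ to the union of the remaining cycles, and at least $|I|/n$ of them end on the same cycle $Z'$. Partition each of $V(Z),V(Z')$ into at most $2n+1$ subpaths, each with at most a fraction $1/(2n)$ of the edges of its cycle and at most $\lceil|I|/2\rceil$ vertices of $I$. Two of the paths join the same two subpaths. They merge $Z$ and $Z'$, losing at most a fraction $1/(2n)$ of the length and keeping $\lfloor|I|/2\rfloor$ vertices of $I$. Since $(1-1/(2n))^n\ge1/2$, we are done.
\end{proof}

From now on, notions defined by a haven refer to $\beta$ unless another haven is named. Put
\[\mu_k(U):=\max\{\|P\cap U\|_k:\ P\text{ is a path in }G\}.\]

\begin{lemma}\label{lem:add}
Let $Z$ be a cycle of rank greater than $6k$, and let $W\subseteq V(Z)$ have rank at most $k$. There is a set $J$, of rank bounded in terms of $k$, with the following property. Let $Z'$ be a cycle (a path) of rank greater than $6k$ avoiding $J$, and let $W'\subseteq V(Z')$ have rank at most $k$ (and contain both end-vertices). Then $W\cup W'$ lies on a cycle (a path) of rank greater than $6k$.
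\end{lemma}

\begin{proof}
Let $U$ consist of $W$ and its neighbours on $Z$. It has rank at most $3k$. Put $J:=\cl_{6k}(U)$. Define $U'$ likewise, and let $Y$ be a tight cut for $U\cup U'$. Let $F$ consist of the edges of $Z$ with an end-vertex in $W$ or in a component of $G-Y$ meeting $U$. Then $F$ avoids $\beta(Y)$ while $Z$ does not, so $F$ is a linear forest. Its end-vertices lie in $Y$, and $V(F)\subseteq J$. Define $F'$ in the same way, after closing $Z'$ by a virtual edge if it is a path. The two forests are disjoint, and Lemma~\ref{lem:join} applies to $F\cup F'$.
\end{proof}

In the next lemma, a tour which is a cycle is regarded as a path by deleting an arbitrary edge.

\begin{lemma}\label{lem:light}
For every $k$ there is a $k'$ such that the following holds. If $\mu_k(U)\le w$, then there is a set $X$ with $|X|\le k'$ such that every tour avoiding $X$ has at most $24w$ vertices of $U$ outside an initial and a final segment, each of rank at most $k'$.
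\end{lemma}

\begin{proof}
It suffices to find $X$ of bounded size such that no cycle of rank at least $2$ in $\beta(X)$ has more than $4w$ vertices in $U$. Indeed, we can then apply Lemma~\ref{lem:close}(i) in $\beta(X)$ to the shortest initial and final segments of rank $3$ there.

Suppose there is no such $X$. By Lemma~\ref{lem:merge}(i), any set of bounded rank is avoided by a cycle of rank greater than $6k(k+1)$ with more than $2w$ vertices in $U$. As $\mu_k(U)\le w$, more than $w$ of these form a set of rank at most $k$. Choose such sets $W_1,\dots,W_{k+1}$ in turn. Each time, let the new cycle avoid the span of the earlier sets and the set $J$ given for their union by Lemma~\ref{lem:add}. Then all $W_i$ lie on one cycle. Any choice of one vertex from each $W_i$ is independent, so every set of rank at most $k$ misses some $W_i$. Hence $\mu_k(U)>w$, a contradiction.
\end{proof}

\section{Cells}
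\label{sect:cells}

\subsection{The drawing}

Embed $G$ in the sphere. In each face, with boundary walk $v_1\dots v_m$, add a cycle $u_1\dots u_m$ and a vertex $z$, and join $u_i$ to $v_i$, $v_{i+1}$, and $z$. This gives a simple triangulation. By Koebe's theorem~\cite{Ko36} it is the tangency graph of a packing of discs in the plane. Put each vertex at the centre of its disc and draw the edges as segments. We identify $G$ with the resulting drawing.

The \emph{basic discs} are the discs of the packing, the discs inscribed in the bounded triangles, and the three half-planes beyond the sides of the outer triangle. The incircle of a triangle passes through its three points of tangency, so the basic discs cover the plane. No point is interior to more than three of them. The interior of a basic disc meets only edges incident with its centre.

The \emph{width} of an annulus is the difference of its radii divided by the outer radius. A connected set \emph{crosses} the annulus if it meets both boundary circles. Given a point $o$ and $0\le r<r'$, put
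\[A_i:=\{x:\ r/c_i\le|x-o|\le c_ir'\},\qquad c_i:=1.1+i/10,\qquad 0\le i\le4.\]
We call $A_4$ a \emph{zone}. The one or two annuli between $A_i$ and $A_{i+1}$ are \emph{rings}; they have width at least $1/15$. We only use zones in general position: circles about $o$ whose radius is a positive rational multiple of $r$ or $r'$ contain no vertex and are tangent to no edge. This can be arranged by a small change of the positive radii.

A \emph{cell} $Q$ is a component, containing a vertex, of the intersection of the drawing with a zone. We also write $Q$ for the connected graph formed by the vertices and entire edges in it, and $Q_i$ for the subgraph lying in $A_i$. Cells are \emph{scattered} if their zones are pairwise disjoint. Comparing areas gives two facts about an annulus of width $w$, scaled to outer radius $1$.

\smallskip
\noindent (A1) Some $O(w^{-2})$ vertices meet all edges crossing it. Indeed, such an edge has an end-vertex whose disc meets the annulus and has radius at least $w/2$.\\[1mm]
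(A2) It is crossed by $O(w^{-2})$ members of any family of disjoint zones. Indeed, such a zone contains a disc of radius $w/8$ meeting the annulus.
\smallskip

For a zone, let $B$ be the set of $O(1)$ vertices given by (A1) for the rings between $A_2$ and $A_3$.

\begin{lemma}\label{lem:gaps}
Let an annulus of width $w$ be cut into $m\ge2$ \emph{gaps} by $m$ disjoint arcs which join its boundary circles and lie in a subgraph of $G$ of maximum degree at most $3$. For every $k$, all but $O(k^2/w^2)$ gaps can be declared \emph{narrow} so that the following holds. The closed union of fewer than $m$ consecutive narrow gaps contains $k$ disjoint connected subgraphs of $G$, lying in the middle third of the annulus, each sharing a vertex with every one of the given arcs in this union.
\end{lemma}

\begin{proof}
Scale the outer radius to $1$ and put $\delta:=w/(10k)$. A gap is narrow if every face of $G$ meeting it in the middle third has diameter less than $\delta$. Take $k$ concentric circles in the middle third, at distance at least $3\delta$ from each other and $\delta$ from its boundary. Each has an arc traversing the given union of gaps. The boundaries of the faces met by this arc form a connected subgraph within distance $\delta$ of the circle. These subgraphs are as required.

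Put $\rho:=\delta/50$. We claim that a gap which is not narrow meets a basic disc of radius greater than $\rho$ within distance $\delta$ of the middle third. Suppose not. The gap contains a curve inside one face, starting in the middle third and ending when it first reaches distance $\delta/3$ from its start. From any point of the curve we can walk, inside this face, through a basic disc containing the point, the inscribed disc of its triangle, the disc of some $u_i$, and the disc of $z$, to $z$. The walk stays in the gap, so each disc entered has radius at most $\rho$. Hence the whole curve is within $7\rho$ of $z$, contradicting $14\rho<\delta/3$.

So each gap which is not narrow meets an open disc of radius $\rho$ lying in a basic disc and near the middle third; assign it one. For a point $p$ in an assigned disc, the part of an open basic disc within $2\rho$ of $p$ lies in the annulus and is cut by at most three segments of the arcs. It therefore meets at most seven gaps. Thus each point lies in the discs assigned to at most $21$ gaps, and there are $O(\rho^{-2})$ such gaps.
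\end{proof}

A \emph{lane} of a cell $Q$ is a path of $G$ which starts in $Q_1$ and whose drawing leaves $A_2$. Its \emph{head} is its longest initial subpath in $Q_2$. Before leaving $A_2$, a lane crosses a ring between $A_1$ and $A_2$. So Lemma~\ref{lem:gaps} yields the following.

\begin{lemma}\label{lem:runs}
Any family of disjoint lanes of $Q$ splits into $O(k^2)$ classes such that, for each class with at least two lanes, $Q_2$ has $k$ disjoint connected subgraphs each meeting all heads of the class.
\end{lemma}

A \emph{$k$-run} is a subfamily of such a class whose starting vertices have rank at least $2k$. For $|X|<k$, all its heads which avoid $X$ lie in one component $\eta(X)$ of $Q_2-X$. This is the \emph{haven of the run}. By (H3) we have $\eta(X)\subseteq\beta(X)$, also after extending $\eta$ to a larger subgraph of $G$. So $\eta$-independent sets are independent. The starting vertices of any $k$ lanes of the run have infinite $\eta$-rank. We also note:

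\smallskip
\noindent (R) A block of $Q$ of $\eta$-rank at least $2$ meets every head of the run. Likewise, a block of $\eta(X)$ of rank at least $2$ in $\eta(X)$ meets every head avoiding $X$.
\smallskip

\noindent Otherwise a cut vertex $v$ in the block would separate it from a head, and this head lies in the component which the haven assigns to $\{v\}$.

\begin{lemma}\label{lem:pack}
There is a constant $c>0$ such that the following hold.

{\rm (i)} Let the vertices have non-negative weights with sum $s$, such that each set of finite rank $j$ has weight at most $2j$. For every $m\ge1$ there are $\lfloor 2cs/m\rfloor$ scattered cells $Q$ with weight at least $m$ in $Q_0$.

{\rm (ii)} If $\|W\|_k\ge w>0$ and $m\le ck$ is a positive integer, then there are $m$ scattered cells $Q$ with $\|W\cap Q_0\|_{\lfloor ck/m\rfloor}\ge cw/m$.
\end{lemma}

\begin{proof}
(i) We use a theorem of Grigor'yan, Netrusov, and Yau~\cite[Theorem 1.1]{GNY04}, which builds on work of Korevaar~\cite{Ko93}. It says that for a non-atomic measure of finite mass $s$ in the plane and any $n$, there are $n$ sets $\{r\le|x-o|<r'\}$ of mass $\Omega(s/n)$ such that the corresponding sets $\{r/2\le|x-o|<2r'\}$ are disjoint. Spread the weight of each vertex over a tiny disc and take $n=\lfloor2cs/m\rfloor$. For small $c$, each set receives weight from several vertices, and all but at most one of these lie in its $A_0$. So we get $n$ disjoint zones with weight $\Omega(m/c)$ in $A_0$.

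All but $O(1)$ of this weight lies in $\beta(B)$. If all vertices of $\beta(B)$ lie in $A_2$, they belong to one cell. Otherwise every cell containing a vertex of $\beta(B)$ in $A_0$ contains an entire lane. Lanes contained in different cells cannot be joined as in Lemma~\ref{lem:gaps}, so there are $O(1)$ such cells. One of them is as required.

(ii) Choose greedily $p:=\lceil w/k\rceil$ disjoint independent $k$-subsets of $W$, and give their vertices weight $1/p$. A set of rank $j$ has weight at most $j$. By (i) there are $m$ scattered cells with weight at least $2ck/m$ in $Q_0$. After removing a set of rank at most $ck/m$, at least $pck/m\ge cw/m$ vertices remain.
\end{proof}

\subsection{Rerouting}

\begin{lemma}\label{lem:cross}
Let $Q$ be a cell and $i\le3$. Let $F$ be a subgraph of $G$ of maximum degree at most $3$ which, together with some virtual edges, forms a closed trail. Suppose that its vertices in $Q\cap(A_{i+1}\setminus A_i)$ have degree $2$ and meet no virtual edge. Then $F$ can be changed inside $Q\cap(A_{i+1}\setminus A_i)$, keeping these properties, so that only $O(1)$ arcs of $F\cap Q$ cross the rings between $A_i$ and $A_{i+1}$.
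\end{lemma}

\begin{proof}
We treat each ring separately. For an annulus $\mathcal R$ in it, the \emph{arcs} are the components of $F\cap Q\cap\mathcal R$; we may assume $F\not\subseteq\mathcal R$. Let $m_j$ be least such that, for every $F$ and every $\mathcal R$ obtained from the ring by $j$ successive trisections, a change inside $Q\cap\mathcal R$ leaves at most $m_j$ crossing arcs. We show that
\[m_j\le\max\{m_{j+1}/100,\ O(9^j)\}.\]
Since always $m_j\le2|E(G)|$, this gives $m_0=O(1)$.

Suppose the inequality fails, and let $F$ and $\mathcal R$ attain $m_j$. First change $F$ so that the inner and the outer third of $\mathcal R$ are each crossed at most $m_{j+1}$ times. Then at most $2m_{j+1}$ arcs meet the middle third. Fix all other arcs, and reroute these \emph{movable} arcs so that the number $m\ge m_j$ of crossing arcs is smallest. There are at most $200m$ movable arcs.

Each crossing arc lies between two gaps, whose closed union is a disc. At least half of these discs contain at most $1200$ movable arcs. By Lemma~\ref{lem:gaps} with $k=1200$, one such disc $\Delta$ consists of narrow gaps. Let its crossing arcs be $p_1q_1,p_2q_2,p_3q_3$, in this order, with $p_1,p_2,p_3$ on the inner circle.

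The rest of the closed trail consists of three trails pairing up these six points. One of the pairs $p_1p_2,p_2p_3$ joins two different trails; choose it. Then one of $q_1q_2,q_2q_3$ joins the two trails now present; choose it, and pair the two remaining points. Together with the end pairs of the other movable arcs in $\Delta$, this pairing is cross-free. Realising it gives a closed trail with $m-2$ crossing arcs, a contradiction.

To realise it in $Q\cap\Delta$ minus the fixed arcs, we use a theorem of Robertson and Seymour~\cite{RS86}. A cross-free pairing of vertices on the boundary of a disc is realised by disjoint paths if the following holds. Whenever a curve meeting the graph only in vertices splits the boundary into two closed intervals, it contains at least as many vertices as there are pairs meeting both intervals. If one interval misses all $p_h$ or all $q_h$, then the new pairing has no more such pairs than the old one, which is realised. Otherwise the curve separates the two sides $p_1q_1$ and $p_3q_3$ of $\Delta$. It then meets all $1200$ subgraphs given by Lemma~\ref{lem:gaps}.
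\end{proof}

Fix an absolute constant $a$ which bounds both $|B|$ and the number of arcs in Lemma~\ref{lem:cross}. Given a path, shorten it until its end-vertices are in $Q_i$, close it by a virtual edge, and apply the lemma. This shows:

\smallskip
\noindent (C) For $i\le3$, the vertices which a path of $G$ has in $Q_i$ are covered by at most $a$ paths in $Q_{i+1}$.
\smallskip

Let $H(Q)$ be the subgraph of $G$ induced by $V(Q_3)\cup B$. Its \emph{exits} are its vertices in $B$ or outside $A_2$. Only exits have neighbours outside $H(Q)$. Given a run in $Q$, extend its haven $\eta$ to $H(Q)$. A vertex $x\in V(Q_1)\setminus B$ is \emph{$k$-generic} if no $k$-island $D$ of $H(Q)$ with $x\in N[D]$ contains an exit. Note that a $k$-island of $H(Q)$ without exits is a $k$-island of $G$, because $\eta(X)\subseteq\beta(X)$.

\begin{lemma}\label{lem:generic}
The vertices of $Q_1$ which are not $k$-generic have $\eta$-rank bounded in terms of $k$.
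\end{lemma}

\begin{proof}
Work in $H(Q)$. Take a maximal sequence of pairs $(x_i,D_i)$ such that $D_i$ is a $k$-island with an exit, $x_i\in Q_1\cap N[D_i]$, and $D_i\cup\{x_i\}$ avoids $B$ and all earlier sets $N[D_j]$. Each $D_i\cup\{x_i\}$ contains a lane, and these lanes are disjoint. Apply Lemma~\ref{lem:runs} with $k+1$. If lanes $j<i$ were in one class, some connected subgraph avoiding $N(D_j)$ would meet both, which is impossible. So the sequence has $O(k^2)$ terms, and $J:=B\cup\bigcup_iN[D_i]$ has bounded rank. By maximality, every vertex of $Q_1$ outside $\cl_k(J)$ is $k$-generic. Now use Lemma~\ref{lem:closure}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $Q$ be a cell with a run whose haven $\eta$ has large order, and let $C$ be a tour with no end-vertex in $Q$.

{\rm (i)} Let a path $P$ share with $C$ only its two end-vertices, and let these be $2a$-generic. Then at most $2|C\cap Q|$ edges of $P$ have no end-vertex in $Q$.

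{\rm (ii)} Let $W$ be a set of $(k+2a)$-generic vertices of $\beta$-rank at most $k$, lying on a cycle $Z$ which avoids $B$ and has $\beta$-rank greater than $k+2a$. Suppose that $C$ avoids $\cl_{k+2a}(W)$, taken with respect to $\beta$, and that $C\cap Q_2$ has $\eta$-rank greater than $k+2a$. Then $|W|\le3|C\cap Q|$.
\end{lemma}

\begin{proof}
Let $F$ be $C$, closed by a virtual edge if it is a path. In case (i), add $P$ and a virtual edge between its end-vertices $x_1,x_2$. Apply Lemma~\ref{lem:cross} with $i=3$ and drop the virtual edge $x_1x_2$. The resulting graph $F'$ is connected, and its vertices other than $x_1,x_2$ have degree $2$.

Call an edge of $F'$ \emph{inner} if it meets a component of the drawing $F'\cap Q$ which meets $A_3$, and \emph{outer} otherwise. Every edge of $F$ with no end-vertex in $Q$ is an outer edge. Let $H'$ be $H(Q)$ with the inner edges added, and extend $\eta$ to $H'$. Let $E$ be the set of vertices of $H'$ on outer edges. Each of them is in $B$ or is reached by an inner edge leaving the zone. So $|E|\le2a$, and $E$ misses $Q_3$.

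Let $Y$ be a tight cut in $H'$ for $E$ in case (i), and for $E\cup W$ in case (ii). Then $|Y|\le2a$ and $|Y|\le k+2a$, respectively. Let $F_1$ consist of the outer edges and the edges of $F'$ with an end-vertex in a component of $H'-Y$ meeting $E$. Then $F_1$ avoids $\eta(Y)$, and each of its vertices outside $Y$ keeps all its edges of $F'$. Moreover, if a component of $H'-Y$ other than $\eta(Y)$ contains a generic vertex or a neighbour of one, then it is an island of $H(Q)$ without exits. Hence it misses $E$ and is an island of $G$.

In case (i) it follows that $F_1$ has no edge at $x_1$ or $x_2$. As $F'$ is connected, $F_1$ is a linear forest with end-vertices in $Y$. Lemma~\ref{lem:join} gives a path or cycle, of the same kind as $C$, containing all edges of $C\cup P$ with no end-vertex in $Q$. It is no longer than $C$, which proves (i).

In case (ii), $F'$ is a cycle meeting $\eta(Y)$, so $F_1$ is again such a linear forest. Let $F_2$ consist of the edges of $Z$ with an end-vertex in a component of $H'-Y$ meeting $W$. These components are islands of $G$, and $Z$ meets $\beta(Y)$. So $F_2$ is a linear forest with end-vertices in $Y$ and at least $|W|-|Y|$ edges. It avoids $\eta(Y)$. Its vertices lie in $\cl_{k+2a}(W)\cap Q_3$, and $F'$ agrees with $C$ in $Q_3$, so $F_2$ is disjoint from $F_1$. Lemma~\ref{lem:join} for $F_1\cup F_2$ gives $|W|-|Y|\le2|C\cap Q|$. Finally, $|Y|\le|C\cap Q|$ by the assumption on the rank of $C\cap Q_2$.
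\end{proof}

\section{Transversal cells}
\label{sect:proof}

Put $t:=7a+6$ and $\mu:=\mu_t$. Choose $\theta>0$ and a family of $M$ scattered transversal cells with $\mu\ge\theta$ so that $M\sqrt\theta$ is largest. Such families exist, as $G$ itself is a cell. We call these $M$ cells \emph{sites}. Thus, for every $\lambda>0$,
\begin{equation}\label{eq:count}
\text{any family of scattered transversal cells with }\mu\ge\lambda\theta\text{ has size at most }M/\sqrt\lambda.
\end{equation}

\subsection{Pockets}

A \emph{pocket} is a 2-connected subgraph disjoint from some tour. The next lemma will be used as a dichotomy: a cell in which a pocket has many attachments to its tour is either a transversal or contains a pocket of twice the circumference.

\begin{lemma}\label{lem:grow}
There are absolute constants $f\ll k_0$ with the following property. Let $\Pi$ be a pocket of circumference at least $g$, disjoint from the tour $C$. Let $f$ disjoint $\Pi$--$C$ paths end in an independent set $I\subseteq V(Q_3)$, where $Q$ is a cell.

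{\rm (i)} We have $\mu(Q)\ge g$.

{\rm (ii)} If $I\subseteq V(Q_2)$ is independent for the haven of a $k_0$-run in $Q$, then $Q$ has a block of circumference at least $2g$ which meets every head of the run.
\end{lemma}

\begin{proof}
Let $I\subseteq V(Q_i)$ with $i\in\{2,3\}$, let $Z$ be a longest cycle of $\Pi$, and put $n:=2t+96a$. Choose $a\ll f_0\ll f$. By Lemma~\ref{lem:pack}(i) and (A2), there are $n+10$ scattered cells $Q'\subseteq Q_{i+1}$, each with at least $f_0$ vertices of $I$ in $Q'_0$. At least $n$ of them contain no end-vertex of $C$ and at most an eighth of the vertices of $Z$.

Let $Q'$ be one of these. By (H2), $f_0$ of its vertices in $I$ start disjoint lanes leading to another of the cells. By Lemmas~\ref{lem:runs} and~\ref{lem:generic}, there is a run of large order for which two of these vertices are $2a$-generic. Any two vertices of $\Pi$ are joined in $\Pi$ by a path containing at least half of the edges of $Z$. So the two generic vertices are joined by a path $P$, otherwise disjoint from $C$, with at least $g/4$ edges having no end-vertex in $Q'$. Lemma~\ref{lem:local}(i) gives $|C\cap Q'|\ge g/8$.

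By (H3), we have $\|C\cap Q_{i+1}\|_t\ge(n-2t)g/8=12ag$. This proves (i). In (ii), the same bound holds for the haven of the run, extended to $Q$. By (C), some path $P'$ in $Q$ has $\|P'\|_6\ge12g$ for this haven. Now apply Lemma~\ref{lem:close}(ii) with $k=0$, and then (R).
\end{proof}

Put $f_1:=4(f+a)$; we may assume $f_1\ll k_0$. Our first pockets come from the following lemma.

\begin{lemma}\label{lem:seed}
There is a constant $c'>0$ such that the following holds for all $n$, all large $R$, and $k\gg nR$. Let $Q^1,\dots,Q^n$ be scattered cells, and let $T$ be a set of rank at least $k$ outside their zones. For each $s$, let $W^s\subseteq V(Q^s_0)$ lie on a path and satisfy $\|W^s\|_k\ge w>0$. Then there are disjoint paths to $T$, with $R$ starting in each $W^s$, whose starting vertices form an independent set. Those from $W^s$ form a $k_0$-run in $Q^s$. For its haven $\eta^s$ and any $|X|\le f_1$, some cycle of rank at least $2$ in $\eta^s(X)$ has length at least $c'w$.
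\end{lemma}

\begin{proof}
Let $R'$ be $R$ times the bound on the number of classes in Lemma~\ref{lem:runs} for $k_0$. By (C), some path $P^s$ in $Q^s_2$ has $\|W^s\cap P^s\|_{nR'}\ge w/a$. Along each $P^s$ in turn, choose $R'$ disjoint subpaths with $\lceil w/(aR')\rceil$ vertices. Start each at the first vertex of $W^s$ beyond the previous subpath which is not in the span of all earlier starting vertices. This succeeds: otherwise all vertices of $W^s\cap P^s$ outside the span would be non-initial vertices of at most $R'$ such subpaths, the last possibly incomplete, and so would number fewer than $w/a$.

Join the starting vertices to $T$ by (H2), and for each $s$ keep $R$ paths forming a $k_0$-run. For a small set $X'$, all but $2|X'|$ of the corresponding subpaths of $P^s$ lie in $\eta^s(X')$. So $\|P^s\|_{7f_1+6}=\Omega(w)$ for $\eta^s$, and Lemma~\ref{lem:close}(ii) applies.
\end{proof}

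\subsection{The number of sites}

\begin{lemma}\label{lem:many}
For every $M_0$, if $K$ is large enough, then $M\ge M_0$.
\end{lemma}

\begin{proof}
Put $u:=\mu(G)\ge\theta$. We first show that $\mu_k(G)>w:=u/400$ for every $k\ll K$. Suppose not, and take $X$ and $k'$ from Lemma~\ref{lem:light} with $U=V(G)$. By Lemmas~\ref{lem:close}(ii) and~\ref{lem:merge}(i), some cycle of large rank has at least $u/12$ vertices. It contains a set $W$ of rank at most $k$ with $|W|\ge u/12-w>24w$. Take $J$ from Lemma~\ref{lem:add} with parameter $k+2k'$, and a tour $C$ avoiding $X\cup J\cup W$. The two segments given by Lemma~\ref{lem:light} contain all but $24w$ vertices of $C$. Lemma~\ref{lem:add} combines them with $W$ into a longer path or cycle, a contradiction.

Choose $M_0\ll m\ll h\ll n\ll R_{h+1}\ll\dots\ll R_0\ll k\ll K$. By Lemma~\ref{lem:pack}(ii), there are $m$ scattered cells $Q$ with $\mu_{\lfloor ck/m\rfloor}(Q_0)\ge cw/m$. If all are transversals, then \eqref{eq:count} gives $M=\Omega(\sqrt m)$ and we are done.

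Otherwise Lemma~\ref{lem:seed}, (R), and (H3) give a pocket of rank at least $R_0$ and circumference at least $g:=cc'w/m$. Note that $2^hg>u$. Take the largest $i\le h$ for which some pocket $\Pi$ has rank at least $R_i$ and circumference at least $2^ig$. Let $C$ be a tour avoiding $\Pi$. Join an independent $R_i$-subset of $\Pi$ to $C$ by disjoint paths. By (H3), we obtain $R_i/2$ disjoint $\Pi$--$C$ paths ending in an independent set.

By Lemma~\ref{lem:pack}(i), (H2), and Lemma~\ref{lem:runs}, there are $n$ scattered cells, each with a $k_0$-run of $2R_{i+1}$ lanes starting in this set. By Lemma~\ref{lem:grow}(i), each has $\mu\ge2^ig$, so $i<h$. By Lemma~\ref{lem:grow}(ii), each has a block of rank at least $R_{i+1}$ and circumference at least $2^{i+1}g$. The choice of $i$ shows that all $n$ cells are transversals. Now \eqref{eq:count} gives $M\ge n\sqrt{g/u}\ge M_0$.
\end{proof}

\begin{lemma}\label{lem:group}
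Let $\mathcal T$ be a family of $n$ scattered transversal cells.

{\rm (i)} If $n\gg m$, there are $\Omega(n/m)$ scattered cells, each containing $m$ members of $\mathcal T$ whose zones lie in its $A_1$.

{\rm (ii)} If $k\ll\ell\ll n$, there are at least $n/\ell$ scattered cells $Q$ with the following properties. The cell $Q$ has a run whose haven $\eta$ has large order in terms of $k$. Some member of $\mathcal T$ consists of $k$-generic vertices of $Q$. For every tour $C$, the set $C\cap Q_2$ has $\eta$-rank greater than $k$.
\end{lemma}

\begin{proof}
For (i), give weight $1$ to one vertex of each member and apply Lemma~\ref{lem:pack}(i) and (A2). For (ii), apply (i) with $k\ll m\ll\ell$. In each resulting cell choose an independent set with one vertex in each of its $m$ members. Join it by disjoint lanes to another of the cells, and pass to a run of large order. A member lies in $\eta(X)$ if $X$ misses both it and the head of its lane in the run. So a set of $\eta$-rank $j$ meets at most $2j$ of the members belonging to the run. Every tour meets all of them, which gives the last assertion. By Lemma~\ref{lem:generic}, one of them consists of $k$-generic vertices.
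\end{proof}

We call the cells in (ii) \emph{groups}, and the chosen generic member of a group its \emph{centre}. Groups are transversals.

\subsection{The spread case}

\begin{lemma}\label{lem:spread}
For every $\eps>0$ there is a $k$ such that, if $K$ is large enough, there are no $\eps M$ or more scattered transversal cells with $\mu_k\ge\eps\theta$.
\end{lemma}

\begin{proof}
Suppose there are such cells. We shall find one pocket which absorbs long cycles from many of them, and then contradict Lemma~\ref{lem:grow}(i). By Lemma~\ref{lem:many}, we may take $M$ larger than all constants below.

\smallskip\noindent Step 1. \emph{Cells which are not transversals.} Lemma~\ref{lem:group}(ii) with parameter $f_1$ gives $\Omega(\eps M)$ groups. By \eqref{eq:count}, there is a $\lambda=\lambda(\eps)$ such that three quarters of them have $\mu\le\lambda\theta$.

The centre of each group contains a set $W$ on a path with $\|W\|_k\ge\eps\theta$. Apply Lemma~\ref{lem:pack}(ii) to $W$ with a large $m_0=m_0(\eps)$. By (A2), at least $m_0/2$ of the resulting cells have their zones in the zone of the group. They have $\mu\ge c\eps\theta/m_0$, so by \eqref{eq:count} at most $M\sqrt{m_0/(c\eps)}$ of them, over all groups, are transversals. Hence in three quarters of the groups one of them is not a transversal.

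So there is a $\delta=\delta(\eps)>0$ and there are at least $\delta M$ groups $\Gamma^s$ with $\mu(\Gamma^s)\le\lambda\theta$ and the following property. The zone of $\Gamma^s$ contains the zone of a cell $Q^s$ which is not a transversal, and some $W^s\subseteq V(Q^s_0)$ lies on a path, lies in the centre of $\Gamma^s$, and has $\|W^s\|_{\lfloor\delta k\rfloor}\ge\delta\theta$. Put $g:=c'\delta\theta$, and call a cell \emph{heavy} if it is a transversal with $\mu\ge g$. Choose an integer $p$ with $pg>4\lambda\theta$, depending only on $\eps$, and then
\[p\ll k_1\ll m\ll q\ll n\ll h\ll R_{h+1}\ll\dots\ll R_0\ll R\ll k.\]

\smallskip\noindent Step 2. \emph{Threads.} By Lemma~\ref{lem:group}(i), there are $\Omega(\delta M/n)$ scattered cells, each containing $n$ of these groups with their zones in its $A_1$. By \eqref{eq:count} and averaging, one of these cells, $S$, satisfies $\mu(S)<2^hg$ and
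\begin{equation}\label{eq:few}
\text{every scattered family of heavy cells with zones in the zone of $S$ has size }O_\eps(n).
\end{equation}
Let its groups be $\Gamma^1,\dots,\Gamma^n$. In the rest of the proof, the sets $A_i$ belong to $S$.

Apply Lemma~\ref{lem:seed} to $Q^1,\dots,Q^n$, with $T$ a transversal outside the zone of $S$. Divide each ring between $A_2$ and $A_3$ into $q$ equal \emph{bands}. Discard the paths with an edge crossing the middle third of a band; by (A1) there are $O(q^3)$ of them. The longest initial subpaths in $S_3$ of the remaining paths are \emph{threads}. There are at least $nR/2$ threads, and each has a vertex in the middle third of every band of one ring. By (H3), a set of rank $j$ meets at most $2j$ threads.

Call a cell \emph{small} if its zone lies in that of $S$ and crosses no ring between $A_1$ and $A_2$. The cells $Q^s$ are small. If a thread has a vertex in $Q_0$ for a small cell $Q$, then $Q\subseteq S$, and the thread contains a lane of $Q$ starting at that vertex.

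For each $b\le q$, give weight $1$ to one vertex of each thread in the middle third of a $b$-th band. By Lemma~\ref{lem:pack}(i) and (A2), there are $\Omega(n/m)$ scattered cells $Q$ with zones inside the $b$-th bands and with $mR$ of these vertices in $Q_0$. In total we get $\Omega(qn/m)$ scattered small cells. By \eqref{eq:few}, one of them, $\widehat Q$, is not heavy.

By Lemma~\ref{lem:runs}, some $(p+1)R$ threads give a $k_1$-run in $\widehat Q$. For at least $p$ values of $s$, say $s\le p$, at least $R/n$ of them start in $W^s$. For each $s\le p$ keep $R_0$ of these which form a $k_1$-run in $Q^s$. Its haven extends $\eta^s$, and we keep this name for it. Let $\mathcal L$ be the set of these $pR_0$ threads, and let $\widehat\eta$ be the haven of their run in $\widehat Q$.

\smallskip\noindent Step 3. \emph{An extremal pocket.} By Lemma~\ref{lem:seed} and (R), $Q^1$ contains a pocket of circumference at least $g$ meeting $R_0$ threads of $\mathcal L$. Take the largest $i\le h$ such that some pocket $\Pi$ of circumference at least $2^ig$ meets at least $R_i$ threads of $\mathcal L$. Let $C$ be a tour avoiding $\Pi$. We may assume that $\Pi$ is a block of $G-V(C)$. We claim:

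\smallskip
\noindent $(\ast)$ If a small cell $Q$ is not heavy, and $R_{i+1}$ threads of $\mathcal L$ give a $k_0$-run in it, then no $f$ disjoint $\Pi$--$C$ paths end in a subset of $Q_2$ independent for the haven of this run.
\smallskip

\noindent Otherwise Lemma~\ref{lem:grow}(i) gives $2^ig\le\mu(Q)\le\mu(S)$. So $i<h$ and $Q$ is not a transversal. Then the block from Lemma~\ref{lem:grow}(ii) is a pocket contradicting the choice of $i$.

Next, $C$ meets fewer than $R_i/2$ of the threads of $\mathcal L$ which meet $\Pi$. Otherwise take a $\Pi$--$C$ path in each such thread, and give its end-vertex on $C$ weight $1$. By Lemma~\ref{lem:pack}(i), (A2), \eqref{eq:few}, and Lemma~\ref{lem:runs}, some small cell which is not heavy has a $k_0$-run of $R_{i+1}$ lanes along threads, starting at these end-vertices. Some $f$ of them are independent for its haven, contrary to $(\ast)$.

Call a thread of $\mathcal L$ \emph{good} if it meets $\Pi$ and avoids $C$. We have shown that at least $R_i/2$ threads are good. We need one more observation.

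\smallskip
\noindent $(\dagger)$ Let $\eta$ be a haven in a subgraph $H$ of $G$. Suppose that $C\cap H$ has $\eta$-rank at least $f_1$, and that $f_1$ vertices on distinct good threads are $\eta$-independent. Then $f+a$ disjoint $\Pi$--$C$ paths end in an $\eta$-independent set.
\smallskip

\noindent Indeed, join these $f_1$ vertices to $C$ by disjoint paths in $H$, each stopped at its first vertex on $C$. By (H3), some $f_1/2$ of the end-vertices are $\eta$-independent. The corresponding paths, each together with its thread, form $f_1/2$ connected subgraphs joining $\Pi$ to these end-vertices and otherwise avoiding $C$. No vertex lies in more than two of them. So Menger's theorem gives $f_1/4=f+a$ disjoint paths in their union.

\smallskip\noindent Step 4. \emph{The pocket is too long.} By $(\ast)$ and $(\dagger)$, there is a set $\widehat X$ with $|\widehat X|<f_1$ such that $\widehat\eta(\widehat X)$ avoids $C$. By Lemma~\ref{lem:join} and (R), it has a 2-connected block meeting every thread of $\mathcal L$ which avoids $\widehat X$. Two good threads join this block to $\Pi$, so it lies in $\Pi$. Thus all but $R_i/2+f_1$ threads of $\mathcal L$ are good.

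We can now apply $(\ast)$ and $(\dagger)$ in $Q^s$ for every $s\le p$. This gives a set $X^s$ with $|X^s|<f_1$ such that $\eta^s(X^s)$ avoids $C$. By Lemmas~\ref{lem:seed} and~\ref{lem:merge}(i), $\eta^s(X^s)$ contains a cycle $Z^s$ of length at least $g/2$ whose rank there is large in terms of $p$. These $p$ cycles are disjoint.

Let $\zeta$ be the haven of $G-V(C)$ extending the one induced in $\widehat\eta(\widehat X)$. For any set $X$ with $|X|<k_1-f_1$, some good thread from $W^s$ avoids $X\cup X^s\cup\widehat X$. It joins $\eta^s(X^s\cup X)$ to $\zeta(X)$. So every $Z^s$ has large $\zeta$-rank. By Lemma~\ref{lem:merge}(ii), $G-V(C)$ has a cycle of $\zeta$-rank at least $2$ and length at least $pg/4>\lambda\theta$. The block $\Pi$ also has $\zeta$-rank at least $2$, so it contains this cycle.

Finally consider the haven of the group $\Gamma^1$, in $H(\Gamma^1)$. The starting vertices of $f_1$ good threads from $W^1$ are independent and $f_1$-generic. Islands containing them are islands of $G$, so they are independent for this haven too. By Lemma~\ref{lem:group}(ii), $C$ has rank greater than $f_1$ for it. Apply $(\dagger)$, and discard the at most $a$ paths ending in the set $B$ of $\Gamma^1$. Lemma~\ref{lem:grow}(i) now gives $\mu(\Gamma^1)>\lambda\theta$, a contradiction.
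\end{proof}

\subsection{The concentrated case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eps_0:=1/(24a+24)$. By Lemma~\ref{lem:spread}, there is a constant $k$ such that at least half of the sites have $\mu_k<\eps_0\theta$. Apply Lemma~\ref{lem:group}(ii) to these sites with parameter $k+2a$, obtaining at least $M/(2\ell)$ groups. Put $\eps:=\min\{\eps_0/100,1/(4\ell)\}$. By Lemma~\ref{lem:spread} again, there is a constant $k_2$ such that at least $M/(4\ell)$ groups $Q$ have $\mu_{k_2}(Q)<\eps\theta$. For these, Lemma~\ref{lem:light} with $U=V(Q)$ gives a constant $k'$ and sets $X_Q$. By Lemma~\ref{lem:many}, we can select $2k'+1$ such groups.

Let $Q$ be a selected group with centre $T$. We have $\mu(T)\ge\theta$ and $t=7a+6$. So Lemma~\ref{lem:close}(ii) with $X=B$, followed by Lemma~\ref{lem:merge}(i), gives a cycle avoiding $B$, of rank greater than $k+2a$, with at least $\theta/(12a+12)=2\eps_0\theta$ vertices in $T$. Since $\mu_k(T)<\eps_0\theta$, at least $\eps_0\theta$ of these vertices form a set $W_Q$ of rank at most $k$.

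By Lemma~\ref{lem:closure}, the union of the sets $X_Q$ and $\cl_{k+2a}(W_Q)$ over the selected groups has rank bounded by an absolute constant. For large $K$, some tour $C$ avoids it. Regard $C$ as a path, as in Lemma~\ref{lem:light}. Its longest initial segment of rank at most $k'$ meets at most $k'$ groups, because groups are disjoint connected transversals. The same holds at the other end. So some selected group $Q$ misses both segments. Then $Q$ contains no end-vertex of $C$, and $|C\cap Q|\le24\eps\theta$. Lemma~\ref{lem:local}(ii) yields
\[\eps_0\theta\le|W_Q|\le3|C\cap Q|\le72\eps\theta<\eps_0\theta.\]
This contradiction completes the proof.
\end{proof}

\section{Concluding remarks}
\label{sect:last}

\noindent\textbf{1. The constant.} The value of $K$ given by our proof is very large, and we have not computed it. The planar graphs in~\cite{Za76} show that $K\ge3$. We do not know whether there is a connected planar graph in which any three vertices are missed by a longest path, or a 2-connected one with this property for cycles.

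\smallskip
\noindent\textbf{2. Gr\"unbaum's classes.} Let $\Gamma(j,k)$ consist of the graphs whose longest cycles miss exactly $k$ vertices and can miss any $j$ given vertices~\cite{Gr74}. By~\cite{LW26}, no class $\Gamma(j,j)$ is empty. By Corollary~\ref{cor:apex}, a 2-connected member of $\Gamma(j,k)$ with $j\ge K$ stays non-planar after deleting any $j-K$ vertices, whatever the value of $k$.

\smallskip
\noindent\textbf{3. Surfaces and minors.} Planarity enters only through Section~\ref{sect:cells}. Are $\lpt$ and $\lct$ bounded on the connected and the 2-connected graphs, respectively, of every fixed genus? Does this hold in every proper minor-closed class?

\end{document}
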